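\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\nb}{\bar n}

\begin{document}

\title{\textbf{Near-critical behaviour of activated random walks on a regular tree}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study activated random walks on the regular tree of degree $b+1\geq3$ when the density $\mu$ increases to its critical value $\mu_c$. We prove that the mean number of jumps from a site is equivalent to $\frac{b}{b-1}\log\frac{1}{\mu_c-\mu}$, for every sleep rate and for all i.i.d.\ initial conditions with bounded moments. We also identify two critical exponents: the mean size of an avalanche is $(\mu_c-\mu)^{-1+o(1)}$, and the density of sites which are never visited is $(\mu_c-\mu)^{1+o(1)}$.
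\end{abstract}

\noindent{\small{\bf A.M.S. Classification.} 60K35, 82C22, 82C27}

\section{Introduction}

Activated random walk is a conservative particle system which has become a standard model of self-organized criticality, see \cite{DRS10,Rolla20}. It has a phase transition: the motion dies out locally when the density of particles is below a critical value $\mu_c$, and it goes on forever above this value. Following the work of Rolla and Sidoravicius \cite{RS12}, the transition was shown to be non-trivial on $\Z^d$ and on regular trees (\emph{c.f.} \cite{AFG22,ST18} and the references therein), and $\mu_c$ was shown not to depend on the initial distribution \cite{RSZ19}.

Much less is known about the behaviour of the system close to $\mu_c$. The problem of describing this behaviour and finding the critical exponents was raised, for the lattice, in \cite{DRS10} and in \cite[Sections 1.4 and 1.5]{Rolla15}. The totally asymmetric model on $\Z$ and the case of an infinite sleep rate are studied in \cite{CRS14}. Precise results also exist on the complete graph \cite{JKM26}. In all these cases the critical density is explicit. For symmetric walks on $\Z$, the critical density has been identified with the density of the driven-dissipative chain \cite{Forien25,HJJ24}, whose stationary state is studied further in \cite{JJM26}. On trees, the available results concern the value of $\mu_c$ \cite{JKM25,ST18}.

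In this paper, we determine the near-critical behaviour of the fixating phase on every regular tree of degree at least $3$, although the value of $\mu_c$ remains unknown.

\medskip

We first describe the dynamics informally. An i.i.d.\ number of active particles, with mean $\mu$, is placed at each vertex of the tree, and a sleep rate $\lambda\in(0,\infty)$ is fixed.
\begin{itemize}
\item An active particle jumps at rate $1$ to a uniformly chosen neighbour.
\item An active particle which is alone on its site falls asleep at rate $\lambda$. It then stays still until another particle arrives and wakes it up.
\end{itemize}
For $\mu<\mu_c$, each site sees finitely many jumps. We ask how fast this number grows as $\mu$ increases to $\mu_c$, and how the final configuration responds to one more particle.

\subsection{The model}

Let $\T$ be the regular tree of degree $D=b+1$, with $b\geq2$, rooted at a vertex $o$. We write $|x|$ for the height of $x$, $x^-$ for its father when $x\neq o$, and $\T^x$ for the subtree made of $x$ and its descendants. A simple random walk started at distance $j$ from a site hits this site with probability $b^{-j}$, and visits it $Gb^{-j}$ times on average, where
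\[
G=\frac{b}{b-1}.
\]

We use the site-wise representation of \cite{RS12}, in which we group consecutive sleep instructions together. Each site $x$ carries a stack of \emph{instructions}
\[
\sigma_x(0),\ \xi_x(1),\ \sigma_x(1),\ \xi_x(2),\ \sigma_x(2),\ \ldots
\]
The \emph{jumps} $\xi_x(j)$ are uniform among the neighbours of $x$. The \emph{marks} $\sigma_x(j)$ are Bernoulli variables with parameter $p=\lambda/(1+\lambda)$, and $\sigma_x(j)=1$ means that a lone particle at $x$ falls asleep after exactly $j$ jumps from $x$. All these variables are independent, and independent of the initial configuration $\eta:\T\to\N=\{0,1,\ldots\}$.

Let $L_{xy}(k)=\sharp\{j\leq k,\ \xi_x(j)=y\}$. Given $V\subset\T$ and $t:V\to\N$, extended by $0$ outside $V$, we call $L_{xy}(t(x))$ the \emph{flow} of $t$ from $x$ to $y$, and we set
\[
h_t(x)=\eta(x)+\sum_{y\sim x}L_{yx}(t(y))-t(x).
\]
We say that $t$ \emph{stabilizes} $\eta$ in $V$ if
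\begin{equation}\label{stab}
h_t(x)\leq\sigma_x(t(x))\quad\hbox{for all }x\in V.
\end{equation}
Negative values of $h_t$ are allowed. When $V$ is finite, start from $t=0$ and repeatedly \emph{topple} a site of $V$ where (\ref{stab}) fails, \emph{i.e.} increase $t$ by one at this site. The procedure stops almost surely, and its result is the \emph{odometer} $u^V_\eta$. When $V$ is infinite, $u^V_\eta$ is the supremum of the odometers of the finite subsets of $V$. We write $u=u_\eta=u^\T_\eta$. Thus $u(x)$ is the total number of jumps from $x$.

We need the following known facts. There exists $\mu_c=\mu_c(b,\lambda)$ such that, for every i.i.d.\ configuration with finite mean $\mu$,
\begin{equation}\label{known}
u<\infty\ \hbox{ a.s. if }\mu<\mu_c,\qquad u=\infty\ \hbox{ a.s. if }\mu>\mu_c .
\end{equation}
This is the theorem of Rolla, Sidoravicius and Zindy \cite{RSZ19}; for trees, see \cite[Theorem 2.13 and Section 12.2]{Rolla20}. Moreover, $0<\mu_c<1$ by \cite[Theorem 1.6]{ST18}.

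A site $x$ is \emph{vacant} if $\eta(x)=0$ and the flow of the odometer into $x$ is zero. For an i.i.d.\ configuration, we study the three quantities
\[
m=\E[u(o)],\qquad
\chi=\E\Big[\sum_{x\in\T}\big(u_{\eta+\delta_o}(x)-u_\eta(x)\big)\Big],\qquad
U=\P\{o\hbox{ is vacant}\}.
\]
The susceptibility $\chi$ is the mean number of jumps in the avalanche created by adding an active particle to the final configuration.

\begin{theo}[{\bf Near-critical behaviour}]\label{main}
Let $b\geq2$ and $\lambda\in(0,\infty)$. For each $\mu<\mu_c$, let $\nu_\mu$ be a law on $\N$ with mean $\mu$, and assume that $\sup_\mu\sum_kk^r\nu_\mu(k)<\infty$ for every $r\geq1$. Let $\eta$ be i.i.d.\ with law $\nu_\mu$. Then, as $\mu$ increases to $\mu_c$,
\begin{itemize}
\item[\textup{(a)}] $\displaystyle m\sim\frac{b}{b-1}\log\frac1{\mu_c-\mu}$, and $u(o)/m\to1$ in $L^1$;
\item[\textup{(b)}] $\chi=(\mu_c-\mu)^{-1+o(1)}$;
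\item[\textup{(c)}] $U=(\mu_c-\mu)^{1+o(1)}$.
\end{itemize}
\end{theo}

The theorem covers Poisson, Bernoulli and geometric initial conditions. The constant in (a) depends neither on this choice nor on the sleep rate.

\begin{rem}
The result has a simple heuristic explanation. Near $\mu_c$, the visits to a site look like those of a Poisson number of independent random walks, each of which contributes $G$ visits on average. This suggests $U\approx e^{-m/G}$. On the other hand, the mean effect of an additional particle spreads like a random walk, except for a loss term carried by the vacant sites (Lemma \ref{sumrule}). This suggests $\chi\approx1/U$. Since $\chi$ is the derivative of $m$ with respect to the density, we are led to the equation $m'\approx e^{m/G}$, whose solution blows up as in (a).
\end{rem}

Several of our tools come from earlier work. Moving particles by force to bound the odometer from above is a standard device, \emph{c.f.} \cite{RS12,RSZ19,ST18}. We describe a subtree through the number of crossings of the edge above it, and use monotonicity in this number, as Basdevant and Singh \cite{BS09} do for excited random walks. The local modifications of Lemmas \ref{transport} and \ref{surgery} are of the type used in percolation by Aizenman and Grimmett \cite{AG91}.

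\medskip

In Section \ref{sec2}, we study the effect of additional particles on the odometer. Section \ref{sec3} contains moment estimates for the flow out of a subtree. In Section \ref{sec4}, we prove a rough upper bound on $\chi$ and deduce that $\chi$ is the derivative of $m$. In Section \ref{sec5}, we compute the exponential rate of $U$. Section \ref{sec6} compares $\chi$ with $1/U$ and completes the proof of Theorem \ref{main}. We comment on other graphs in the last section.

\section{The odometer}\label{sec2}

\subsection{The least action principle}

\begin{lem}\label{lap}
\begin{itemize}
\item[\textup{(a)}] If $t$ stabilizes $\eta$ in $V$, then $u^V_\eta\leq t$. If $u^V_\eta$ is finite, then it stabilizes $\eta$ in $V$, with $0\leq h\leq1$ on $V$. The odometer is non-decreasing in $V$ and in $\eta$.
\item[\textup{(b)}] Assume that $u_\eta^V$ is finite and let $V'\subset V$. The restriction of $u^V_\eta$ to $V'$ is the odometer in $V'$ of the configuration obtained by adding to $\eta$ the flow of $u^V_\eta$ coming from $V\setminus V'$.
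\end{itemize}
\end{lem}

\begin{proof}
These facts are classical, and we recall the argument. If $t'\leq t$ and $t'(x)=t(x)$, then $h_{t'}(x)\leq h_t(x)$. Hence the toppling procedure never exceeds a stabilizing function. It also keeps $h$ non-negative. Since the restriction of a stabilizing function to a subset stabilizes any smaller configuration there, (a) follows for finite sets and then in the limit.

Let $u'$ be the odometer described in (b). The restriction of $u^V_\eta$ stabilizes the corresponding configuration, so it is at least $u'$. Replacing $u^V_\eta$ by $u'$ on $V'$ then gives a function which stabilizes $\eta$ in $V$. This proves the reverse inequality.
\end{proof}

In particular, $x$ is vacant in $V$ if and only if $\eta(x)=0$ and $u_\eta^{V\setminus\{x\}}$ sends no particle to $x$. In that case $u_\eta^V=u_\eta^{V\setminus\{x\}}$. Thus neither this event nor the odometer on this event depends on the stack at $x$.

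\subsection{Adding particles}

In this subsection, $\eta$ is any configuration, independent of the instructions, such that $u^V_\eta$ is almost surely finite.

\begin{lem}\label{ghost}
Let $\zeta$ be a deterministic configuration with finitely many particles in $V$. We can construct independent simple random walks, one from each particle of $\zeta$ and stopped on leaving $V$, together with an independent copy of the system started from $\eta$, in such a way that the following holds. On every oriented edge, the flow of $u^V_{\eta+\zeta}$ is at most the flow of the copy plus the number of crossings by the walks.
\end{lem}

\begin{proof}
By induction, we may take $\zeta=\delta_z$. Move a particle from $z$, using at each step the first unread jump of its current site and ignoring the marks, until it leaves $V$. Its path is a simple random walk. By transience, the number $t(x)$ of jumps read at $x$ is finite.

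Delete the first $t(x)$ marks and jumps at each site $x$. The remaining instructions have the original law and are independent of the walk: this is true after any fixed number of steps, and each stack is eventually left unchanged. Let $u'$ be the odometer of $\eta$ for these instructions. Then $t+u'$ stabilizes $\eta+\delta_z$ for the original instructions, and Lemma \ref{lap} applies.
\end{proof}

The next lemma computes exactly what is lost in one step of this comparison. Let $\mathcal E$ be a finite set of oriented edges starting in $V$, and let $f(\eta)$ be the total flow of $u^V_\eta$ across $\mathcal E$. Assume that $\E[f(\eta)]<\infty$. For $x\in V$, set
\[
\Delta_x=f(\eta+\delta_x)-f(\eta)\geq0,\qquad w(x)=\E[\Delta_x],\qquad a(x)=\lambda\,\E[\Delta_x;\ x\hbox{ is vacant}],
\]
and let $w=0$ outside $V$. Vacancy always refers to the configuration without the additional particle.

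\begin{lem}\label{sumrule}
For every $x\in V$,
\[
w(x)+a(x)=\frac1D\sum_{y\sim x}\big(\un_{\{(x,y)\in\mathcal E\}}+w(y)\big).
\]
\end{lem}

\begin{proof}
Let $u'$ be the odometer of $\eta+\delta_{\xi_x(1)}$ for the instructions obtained by deleting $\sigma_x(0)$ and $\xi_x(1)$. Then $u'+\un_{\{x\}}$ is the smallest function which stabilizes $\eta+\delta_x$ and is positive at $x$. Let $f^\circ$ be its flow across $\mathcal E$. The right-hand side in the lemma equals $\E[f^\circ-f(\eta)]$.

The odometer of $\eta+\delta_x$ vanishes at $x$ if and only if $x$ is vacant and $\sigma_x(0)=1$. In this case, $f(\eta+\delta_x)=f(\eta)$. Otherwise, $f(\eta+\delta_x)=f^\circ$. The variable $X=(f^\circ-f(\eta))\un_{\{x\text{ is vacant}\}}$ is independent of $\sigma_x(0)$. Therefore
\[
\E[f^\circ-f(\eta)]-w(x)=p\,\E[X]\qquad\hbox{and}\qquad\E[\Delta_x;\ x\hbox{ is vacant}]=(1-p)\E[X].
\]
We conclude using $p/(1-p)=\lambda$.
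\end{proof}

\begin{lem}\label{transport}
Take $V=\T$ and $f=u(o)$, and set $c_0=\min(p,1-p)/D$. For any sites $x,x'$ at distance $d$,
\[
a(x')\geq\lambda\,c_0^{\,d}\;\E[\Delta_x;\ x'\hbox{ is vacant}].
\]
\end{lem}

\begin{proof}
Fix two neighbours $z,z'$, an integer $k\geq0$ and $e\in\{0,1\}$. Let
\[
A=\{x'\hbox{ is vacant},\ u(z)=k,\ h_u(z)=e\}.
\]
It suffices to prove that $\E[\Delta_z;A]\geq c_0\E[\Delta_{z'};A]$. Indeed, we can then sum over $k,e$ and iterate along the path from $x'$ to $x$.

Let $\iota$ be the map which inserts in the stack of $z$, just before $\sigma_z(k)$, a mark $e$ followed by a jump to $z'$. The image of $\P$ under $\iota$ is $\P$ conditioned on an event of probability at least $c_0$. Hence $\E[X]\geq c_0\E[X\circ\iota]$ for every $X\geq0$.

Suppose that $A$ holds. The function $u$ still stabilizes $\eta$ after the insertion. Moreover, a smaller function which does so also stabilizes $\eta$ before the insertion, because $e\leq\sigma_z(k)$. So the odometer of $\eta$ and its flows are unchanged, and $A$ still holds.

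Now let $t$ stabilize $\eta+\delta_z$ after the insertion. Then $t\geq u$, and $t(z)=k$ is impossible since it would leave at least $e+1$ particles at $z$. Thus $t(z)>k$, and $t-\un_{\{z\}}$ stabilizes $\eta+\delta_{z'}$ for the original instructions. This gives $\Delta_z\circ\iota\geq\Delta_{z'}$ on $A$.
\end{proof}

\section{The flow out of a subtree}\label{sec3}

We shall need configurations slightly more general than i.i.d.\ ones. Fix $\alpha>0$ and a sequence of finite numbers $(A_r)_{r\geq1}$.

\begin{defi}
A configuration $\eta$ is \emph{admissible} if the variables $\eta(x)$ are independent, their law depends only on $|x|$ and is stochastically non-increasing in $|x|$, and
\[
\P\{\eta(x)=0\}\geq\alpha,\qquad\E[\eta(x)^r]\leq A_r\quad\hbox{for all $x$ and $r$.}
\]
It is \emph{homogeneous} if, in addition, it is i.i.d.
\end{defi}

From now on, $\eta$ is admissible. The letters $c,C$ denote positive constants, which may change from line to line. They depend only on $b$, $\lambda$, $\alpha$, $(A_r)$ and on the parameters which are explicitly fixed, such as the order $r$ of a moment.

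For $x\neq o$, let $F_x(k)$ be the flow from $x$ to $x^-$ of the odometer of $\eta+k\delta_x$ in $\T^x$. This is a non-decreasing function of $k$ which depends only on the particles and instructions in $\T^x$. By Lemma \ref{lap}(b), when $k$ particles enter $\T^x$ in a larger system, exactly $F_x(k)$ particles leave it. We set
\[
N_x=F_x(0),\qquad n=\E[N_x]\ \hbox{ for }|x|=1,\qquad\nb=\lceil1+n\rceil .
\]
The law of $N_x$ is stochastically non-increasing in $|x|$. Every stack contains each direction infinitely often, so the odometer in $\T^x$ is finite as soon as $N_x$ is. Lemma \ref{ghost} gives the stochastic domination
\begin{equation}\label{dom}
F_x(k)\preceq N_x+\Bin(k,1/b),
\end{equation}
where the two terms on the right are independent.

\begin{lem}\label{moments}
\begin{itemize}
\item[\textup{(a)}] If $N_x<\infty$ a.s., then $\|N_x\|_r\leq C(1+\E[N_x])<\infty$ for every $r\geq1$.
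\item[\textup{(b)}] For homogeneous configurations, $\Var(N_x)=o(n^2)$ uniformly as $n\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x_1,\ldots,x_b$ be the children of $x$ and let $S=\sum_iN_{x_i}$. Fix $\delta\in(0,1)$. If
\[
\eta(x)+\sum_iF_{x_i}(L_{xx_i}(k))\leq k,
\]
then toppling $x$ exactly $k$ times and stabilizing each $\T^{x_i}$ yields a stabilizing function, so $N_x\leq L_{xx^-}(k)$. By (\ref{dom}), the sum above is stochastically dominated by $S+\Bin(k,1/D)$. Taking $k=\lfloor(1-\delta/2)Dt\rfloor$ and using binomial tail bounds, we get, for all $t>0$,
\[
\P\{N_x>t\}\leq\P\{S>(1-\delta)bt\}+\P\{\eta(x)>\delta t/4\}+Ce^{-ct}.
\]
After integration, this gives
\begin{equation}\label{rec}
\E[N_x^r]\leq\big((1-\delta)b\big)^{-r}\,\E[S^r]+C.
\end{equation}

Assume first that $\eta$ vanishes outside a ball. Then $N_x$ is at most the total number of particles, so all its moments are finite. Let $r\geq2$ be an integer. Expanding $S^r$, and using $N_{x_i}\preceq N_x$ and the log-convexity of moments, we find
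\[
\E[S^r]\leq b\,\E[N_x^r]+b^r\,\E[N_x^{r-1}]\,\E[N_x].
\]
Take $\delta=1/4$. For all large $r$, we have $b(3b/4)^{-r}\leq1/2$, and (\ref{rec}) yields
\[
\|N_x\|_r^r\leq C\|N_x\|_r^{r-1}\,\E[N_x]+C.
\]
This proves the inequality in (a) for large $r$, hence for all $r$.

In general, $N_x$ is the increasing limit of the flows associated with the restrictions of $\eta$ to balls. If their means were unbounded, the case $r=2$ and the Paley--Zygmund inequality would give $\P\{N_x=\infty\}>0$. So (a) follows by monotone convergence.

In the homogeneous case, (\ref{rec}) with $r=2$ reads
\[
n^2+\Var(N_x)\leq(1-\delta)^{-2}\big(n^2+\Var(N_x)/b\big)+C.
\]
Since $\delta$ is arbitrarily small, this proves (b).
\end{proof}

\begin{lem}\label{envelope}
Assume that $n<\infty$ and define $Y_x=\sup_{k\geq0}(F_x(k)-3k/4)$. For every $r\geq1$,
\[
\|Y_x\|_r\leq C\nb\qquad\hbox{and}\qquad\|u(o)\|_r\leq C\nb .
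\]
These bounds remain true if one particle is added to $\eta$ at a deterministic site.
\end{lem}

\begin{proof}
With or without the additional particle, $F_x(k)\preceq N+\Bin(k,1/2)$, where $N$ is a variable such that $\|N\|_r\leq C\nb$ for all $r$. By monotonicity of $F_x$,
\[
Y_x\leq\nb+\sup_{j\geq1}\big(F_x(j\nb)-3j\nb/4\big)_+ .
\]
The $r$-th moment of this supremum is at most
\[
2^r\sum_{j\geq1}\Big(\E\big[(N-j\nb/8)_+^r\big]+\E\big[(\Bin(j\nb,1/2)-5j\nb/8)_+^r\big]\Big)
\leq\frac{C}{\nb}\,\E[N^{r+1}]+C\leq C\nb^r .
\]
Finally, take an integer $k\geq4(\eta(o)+\sum_{|x|=1}Y_x)$. Toppling $k$ times at $o$ and stabilizing each of the $D$ subtrees gives a stabilizing function. Hence $u(o)\leq k$.
\end{proof}

Conversely, (\ref{stab}) at the root gives $u(o)\geq\sum_{|x|=1}N_x-1$. Thus $u$ is almost surely finite if and only if $n<\infty$, and then $m=\E[u(o)]$ satisfies
\begin{equation}\label{mn}
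Dn-1\leq m\leq C\nb .
\end{equation}

\section{A first bound on the susceptibility}\label{sec4}

In this section, $\eta$ is admissible and $n<\infty$. We use the notation $\Delta_x$, $w$, $a$ with $V=\T$ and $f=u(o)$, and we set $\chi=\sum_xw(x)$. In the homogeneous case, this agrees with the definition given in the introduction, since an automorphism of $\T$ exchanges $o$ and $x$.

\subsection{The flux $J$}

The value $w(x)=w_j$ depends only on $j=|x|$, and Lemma \ref{ghost} gives $0\leq w_j\leq Gb^{-j}$. Summing the identity of Lemma \ref{sumrule} over a ball, we get
\begin{equation}\label{flux}
J_j:=b^j(w_j-w_{j+1})=1-\sum_{|x|\leq j}a(x).
\end{equation}
The sequence $(J_j)$ is therefore non-increasing. If one of its terms were negative, $(w_j)$ would be eventually increasing, which contradicts $w_j\to0$. Consequently,
\begin{equation}\label{fluxcons}
\sum_xa(x)\leq1,\qquad\sum_{|x|>j}a(x)\leq J_j,\qquad\chi\geq\sum_{i\geq0}J_i\geq(j+1)J_j .
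\end{equation}

\subsection{Cutting the tree at a site with a small odometer}

Let $y\neq o$ and $x\in\T^y$. For a vertex $v$ on the path $[o,y]$ and an integer $M$, let $u^{[v]}$ be the odometer of $\eta+\delta_x+(M+1)\delta_v$ in $\T^v$. We consider the event
\[
\mathcal D_v=\big\{u^{[v]}(z)>M\hbox{ for every $z$ on the path }(v,y]\big\}.
\]

\begin{lem}\label{deep}
There is an integer constant $C_0$ such that, for $M=C_0\nb$,
\[
\P\{\mathcal D_v\}\leq C(2b)^{-2(|y|-|v|)}.
\]
\end{lem}

We postpone the proof and fix $M=C_0\nb$. For $v\neq o$, consider the odometer of $\eta+k\delta_{v^-}$ in $\T\setminus\T^v$. Let $\Phi_v(k)$ be its value at $o$, and let $H_v(k)$ be its flow into $v$. Both are non-decreasing in $k$ and independent of the particles and instructions in $\T^v$. Define
\[
\Gamma_v=\sum_{k=0}^{M-1}\big(\Phi_v(k+1)-\Phi_v(k)\big)\un_{\{H_v(k)\leq M+1\}} .
\]
Set $g(v)=\E[\Gamma_v]$ for $v\neq o$, $g(o)=\nb$, and
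\[
\Lambda(y)=\sum_{v\in[o,y]}g(v)\,(2b)^{-(|y|-|v|)} .
\]
By Lemma \ref{ghost},
\begin{equation}\label{Lam}
\E[\Phi_v(k)-\Phi_v(0)]\leq Ckb^{-|v|},\qquad\hbox{hence}\qquad\Lambda(y)\leq C\nb\,b^{-|y|}.
\end{equation}

\begin{prop}\label{cut}
Let $y\neq o$ and $x\in\T^y$.
\begin{itemize}
\item[\textup{(a)}] If $B$ is an event determined by the particles and instructions in $\T^y$, then
\[
\E[\Delta_x;B]\leq C\,\P\{B\}^{1/4}\Lambda(y).
\]
\item[\textup{(b)}] If $\eta$ is homogeneous, $z\in\T^y$ and $r\geq1$, then, for all $K\geq1$,
\[
\E\big[\Delta_x;\ u_{\eta+\delta_x}(z)>K\big]\leq C(\nb/K)^r\Lambda(y).
\]
\end{itemize}
\end{prop}

\begin{proof}
Write $u^+=u_{\eta+\delta_x}$. Suppose that $u^+\leq M$ somewhere on $(o,y]$, and let $v$ be the last such vertex. The flow $k$ of $u^+$ from $v$ to $v^-$ is at most $M$. By (\ref{stab}) at $v$, the flow $H_v(k)$ in the opposite direction is at most $M+1$. Lemma \ref{lap} now shows that
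\[
\Delta_x\leq\Phi_v(k)-\Phi_v(0)\leq\Gamma_v\qquad\hbox{and}\qquad u^+\leq u^{[v]}\hbox{ on }\T^v.
\]
In particular, $\mathcal D_v$ holds. If there is no such vertex, then $\mathcal D_o$ holds, $u^+\leq u^{[o]}$ and $\Delta_x\leq u^+(o)$.

Set $B_v=B$ in case (a) and $B_v=\{u^{[v]}(z)>K\}$ in case (b). The event $\mathcal D_v\cap B_v$ is independent of $\Gamma_v$. So the expectation we want to bound is at most
\[
\E[u^+(o);\mathcal D_o\cap B_o]+\sum_{v\in(o,y]}g(v)\,\P\{\mathcal D_v\cap B_v\}
\leq C\Lambda(y)\max_v\P\{B_v\}^{1/4},
\]
where we used H\"older's inequality and Lemmas \ref{envelope} and \ref{deep}. This proves (a).

In the homogeneous case, $u(z)$ has the law of $u(o)$. Applying Lemma \ref{ghost} on $\T$ with $M+2$ additional particles, we see that $\|u^{[v]}(z)\|_{4r}\leq C\nb$. Markov's inequality gives (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{deep}]
Let $v=z_0,\ldots,z_d=y$ be the path. We may assume that $d\geq1$. Write $u_i=u^{[v]}(z_i)$. Set $\beta=\frac{23}{22D}$ and
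\[
Z_i=\max_{z\sim z_i}\,\sup_{k\geq0}\big(L_{z_iz}(k)-\beta k\big),\qquad
Q_i=1+\eta(z_i)+DZ_i+\sum_zY_z .
\]
The last sum runs over the children of $z_i$ which are not on the path, and $Y_z$ is computed for $\eta+\delta_x$. Since $\beta>1/D$, the variables $Z_i$ have exponential tails. Thus the $Q_i$ are independent, with $\|Q_i\|_r\leq C\nb$ for every $r$.

Because $h\geq0$, the value $u_i$ is at most the number of particles which start at $z_i$ or jump to $z_i$. A neighbour $z_j$ on the path sends at most $\beta u_j+Z_j$ particles. A child $z$ off the path sends at most $\frac34(\beta u_i+Z_i)+Y_z$ particles. Since $\beta(2+\frac34(D-2))\leq\frac{23}{24}$ for $D\geq3$, we obtain
\[
u_i\leq\frac{23}{24}\max_{|j-i|\leq1}u_j+(M+1)\un_{\{i=0\}}+\sum_{|j-i|\leq1}Q_j ,
\]
all indices being in $[0,d]$. Let $\rho=47/48$. Multiply the inequality for $u_j$ by $\rho^{|i-j|}$ and take the maximum over $j$. As $\rho>23/24$, this gives
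\[
u_i\leq\max_j\rho^{|i-j|}u_j\leq C_1\Big(M\rho^i+\max_j\rho^{|i-j|}Q_j\Big)
\]
for a numerical constant $C_1$.

Choose $i_0\geq1$ such that $C_1\rho^{i_0}\leq1/2$. Let $R_j$ be the smallest integer $R\geq0$ such that $C_1\rho^RQ_j\leq M/2$. On $\mathcal D_v$, each $i\in[i_0,d]$ satisfies $|i-j|<R_j$ for some $j$. Therefore $2\sum_jR_j\geq d-i_0$.

Set $A=8b^2$ and choose $r$ such that $\rho^{-r}\geq A^2$. Then
\[
A^{2R_j}\leq1+A^2(2C_1Q_j/M)^r .
\]
The expectation of the right-hand side is at most $2$ when $C_0$ is large enough. By independence, $\P\{\mathcal D_v\}\leq A^{i_0-d}\,2^{d+1}=C(2b)^{-2d}$.
\end{proof}

\subsection{Creating a vacant site}

We now assume that, for some fixed $\kappa>0$,
\begin{equation}\label{kappa}
\E[N_x]\geq\kappa\nb\quad\hbox{for all }x\neq o.
\end{equation}
This holds with $\kappa=1/3$ when $\eta$ is homogeneous and $n\geq1$.

\begin{lem}\label{surgery}
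Assume \textup{(\ref{kappa})}. If $v\neq o$ and $v_1$ is the first child of $v$, then $g(v)\leq e^{C\nb}a(v_1)$.
\end{lem}

\begin{proof}
Let $v_1,\ldots,v_b$ be the children of $v$. We shall make $v_1$ vacant, and use $\T^{v_2}$ to adjust the flow out of $v$. Let $K=C_2M$, where $C_2\geq16$ is a large integer constant. Consider the independent events
\begin{align*}
E_1&=\{\eta(v_1)=0,\ \sigma_{v_1}(0)=0,\ \xi_{v_1}(1)=v,\ N_z=0\hbox{ for each child $z$ of }v_1\},\\
E_2&=\{F_{v_2}(0)\geq M,\ F_{v_2}(K)\leq3K/4\},\\
E_3&=\Big\{\eta(v)+\sum_{i\geq3}N_{v_i}\leq K/8\Big\}.
\end{align*}
We first check that each of them has probability at least $e^{-C\nb}$. For $E_3$, this follows from Markov's inequality.

For $E_1$, let $z$ be a site with children $z_1,\ldots,z_b$. By (\ref{dom}) and Markov's inequality, $\eta(z)+F_{z_1}(K)+\sum_{i\geq2}N_{z_i}\leq K$ with probability at least $1/3$. If, in addition, the first $K$ jumps of $z$ point to $z_1$, then $N_z=0$. Thus $\P\{N_z=0\}\geq D^{-K}/3$, which is enough.

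For $E_2$, let $V$ be the set of sites of $\T^{v_2}$ at distance less than $j$ from $v_2$, and let $S$ be the sum of the $N_z$ over the descendants $z$ at distance $j$. By (\ref{kappa}), Lemma \ref{moments} and the Paley--Zygmund inequality, $\P\{N_z\geq\kappa\nb/2\}\geq c$. So we can choose a constant $j\geq1$, not depending on $C_2$, such that $\P\{S\geq M\}\geq3/4$.

Now condition on the event that, at every site of $V$, the first $M$ marks are $0$ and the first $M$ jumps point to the father. This event is independent of $S$ and has probability $((1-p)/D)^{M|V|}$. Each site of $V$ then sends to its father at least the minimum of $M$ and the number of particles it receives. By induction, $F_{v_2}(0)\geq\min(M,S)$. On the other hand, toppling each site of $V$ exactly $M$ times adds at most $bM$ particles to each of these sites. Lemma \ref{ghost}, applied to the remaining instructions, shows that under the conditional law
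\[
F_{v_2}(K)\preceq M+bM|V|+N+\Bin(K,1/2),
\]
where $N$ has the unconditional law of $N_{v_2}$. For $C_2$ large, the right-hand side is at most $3K/4$ with probability at least $3/4$. Hence $\P\{E_2\}\geq e^{-C\nb}$.

\medskip

Fix $k<M$ and work on $E_1\cap E_2\cap E_3\cap\{H_v(k)\leq M+1\}$. For $t\geq k$, let
\[
I(t)=\eta(v)+H_v(k)+F_{v_2}(t-k)+\sum_{i\geq3}N_{v_i},\qquad\tau=\min\{t\geq k,\ I(t)\leq t\}.
\]
Then $\tau\leq k+K$, and $\tau$ does not depend on the stack at $v$. With conditional probability at least $e^{-C\nb}$, this stack has the following form:
\begin{itemize}
\item the marks $\sigma_v(0),\ldots,\sigma_v(\tau)$ are $0$;
\item the first $k$ jumps point to $v^-$, the next $\tau-k$ point to $v_2$, and $\xi_v(\tau+1)=v^-$.
\end{itemize}
Assume that this is the case. Topple $v$ exactly $\tau$ times and stabilize each component of $\T\setminus\{v\}$. This stabilizes $\eta$ without sending any particle to $v_1$. Therefore $v_1$ is vacant and $u_\eta(o)\leq\Phi_v(k)$.

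Now add a particle at $v_1$. It jumps to $v$. Let $t=u_{\eta+\delta_{v_1}}(v)$, and suppose that $t\leq\tau$. Since $\sigma_v(t)=0$, condition (\ref{stab}) at $v$ first gives $t\geq F_{v_2}(0)>k$, and then $I(t)+1\leq t$. Hence $I(t-1)\leq t-1$, which contradicts the definition of $\tau$. So $t>\tau$, at least $k+1$ particles jump from $v$ to $v^-$, and $u_{\eta+\delta_{v_1}}(o)\geq\Phi_v(k+1)$. We have shown that
\[
a(v_1)\geq e^{-C\nb}\,\E\big[\Phi_v(k+1)-\Phi_v(k);\ H_v(k)\leq M+1\big].
\]
Summing over $k<M$ completes the proof.
\end{proof}

\begin{cor}\label{rough}
Assume \textup{(\ref{kappa})}. Then $\sum_x\Lambda(x)\leq e^{C\nb}$ and $\chi\leq e^{C\nb}$. Moreover, for $j\geq1$,
\[
\sum_{|x|\geq2j}w(x)\leq e^{C\nb}/j.
\]
\end{cor}

\begin{proof}
Lemma \ref{surgery} and (\ref{fluxcons}) give $\sum_x\Lambda(x)\leq C\sum_vg(v)\leq e^{C\nb}$. By Proposition \ref{cut}(a), $w(x)\leq C\Lambda(x)$ for $x\neq o$, which yields the bound on $\chi$. In the same way,
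\[
\sum_{|x|\geq2j}w(x)\leq C2^{-j}\sum_vg(v)+C\sum_{|v|\geq j}g(v)\leq e^{C\nb}(2^{-j}+J_j),
\]
and $J_j\leq\chi/j$ by (\ref{fluxcons}).
\end{proof}

\subsection{Increasing the density}

\begin{prop}\label{deriv}
Let $\eta$ be homogeneous, with density at least $\mu_c/2$ and $m<\infty$. Add an independent Poisson number of particles with mean $s$ at each site, and let $m(s)$ and $\chi(s)$ refer to the new configuration. For $0\leq s\leq e^{-C(1+m)}$,
\[
m(s)=m+\int_0^s\chi(s')\,ds'\leq m+1 .
\]
\end{prop}

\begin{proof}
Let $s\leq1$. We first add the particles only at the sites with $|x|\leq R$, and indicate this by a superscript $R$. These configurations are admissible, after a fixed change of $\alpha$ and $(A_r)$. By Lemma \ref{ghost}, each added particle increases the mean of $u(o)$ by at most $G$. Differentiating the Poisson weights is therefore legitimate, and gives
\begin{equation}\label{russo}
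\frac{d}{ds}m^R(s)=\sum_{|x|\leq R}w^{R,s}(x).
\end{equation}

For the initial configuration, $n\geq\P\{\eta(o)\geq1\}(1-p)/D\geq c$, because $\P\{\eta(o)\geq1\}\geq\mu_c^2/(4A_2)$. Adding particles only increases the flows $N_x$. In view of (\ref{mn}), condition (\ref{kappa}) thus holds with a constant $\kappa$ as long as $m^R(s)\leq m+1$. On this range, Corollary \ref{rough} bounds (\ref{russo}) by $e^{C(1+m)}$. It follows that $m^R(s)\leq m+1$ for all $R$ and all $s\leq e^{-C(1+m)}$.

Now let $R\to\infty$. By monotone convergence of the odometers, $m^R(s)$ and each $w^{R,s}(x)$ converge to their homogeneous counterparts. The tail estimate of Corollary \ref{rough} is uniform in $R$, so the right-hand side of (\ref{russo}) converges to $\chi(s)$. We conclude by bounded convergence.
\end{proof}

\section{The density of vacant sites}\label{sec5}

From now on, $\eta$ is homogeneous and $n<\infty$. All asymptotic statements refer to the limit $n\to\infty$, and are uniform in the law of $\eta$. We call a quantity \emph{negligible} if it is $o(e^{-An})$ for every $A>0$. Given a small $\varepsilon>0$, we define two integers $K$ and $\ell$ by
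\begin{equation}\label{scales}
K=\lceil e^{\varepsilon n}\rceil,\qquad K^3\leq b^\ell<bK^3 .
\end{equation}
Since the moment bounds of Section \ref{sec3} hold at every order, $\P\{u(x)>K\}$ and $\P\{F_x(K)>K\}$ are negligible.

\begin{prop}\label{vacancy}
We have $\log U\sim-Dn$ and $m\sim GDn$. Moreover, $u(o)/m\to1$ in $L^1$.
\end{prop}

Fix $x\neq o$ and write $N=N_x$, $F=F_x$ and $q=\P\{N=0\}$. The description of vacancy given after Lemma \ref{lap} shows that
\begin{equation}\label{Uq}
U=\P\{\eta(o)=0\}\,q^D .
\end{equation}
For $j\geq1$, let $V_j$ be the set of sites of $\T^x$ at distance less than $j$ from $x$, and let $\partial_j$ be the set of the $b^j$ sites of $\T^x$ at distance $j$. Let $\psi(y)=b^{-\operatorname{dist}(y,x^-)}$. This function is harmonic on $\T^x$.

\subsection{Preliminaries}

For $z\in\partial_j$, let $k_z$ be the flow of $u^{\T^x}_\eta$ from $z^-$ to $z$. Define
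\[
\bar k=b^{-j}\sum_{z\in\partial_j}k_z,\qquad
X_j=b^{-j}\Big(\sum_{y\in V_j}\eta(y)+\sum_{z\in\partial_j}F_z(k_z)\Big)-\frac{\bar k}{b}.
\]
Every particle which leaves $V_j$ either started there or entered it. Hence $\bar k\leq X_j+\bar k/b$, and therefore
\begin{equation}\label{mass}
\bar k\leq2X_j\qquad\hbox{and}\qquad X_j\geq\frac12\,b^{-j}\sum_{z\in\partial_j}N_z .
\end{equation}

\begin{lem}\label{mart}
Let $\mathcal G$ be the $\sigma$-field generated by the particles and instructions in the subtrees $\T^z$, $z\in\partial_j$. Then
\[
\E\big[e^{(1-b^{-j})X_j}\,\un_{\{N=0\}}\ \big|\ \mathcal G\big]\leq e^j .
\]
In particular, $q\leq Ce^{-n/5}$.
\end{lem}

\begin{proof}
Condition on $\mathcal G$, on $\eta$ and on the marks. Topple the unstable sites of $V_j$ one at a time, with the convention that a subtree $\T^z$ which has received $k'_z$ particles has returned $F_z(k'_z)$ particles. As in Lemma \ref{lap}, this procedure never exceeds the odometer of $\T^x$, and it ends when it reaches this odometer on $V_j$.

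Let $\varphi=1-\psi$, and let $h(y)$ be the current number of particles at $y$. Consider the quantity
\[
\un_{\{\text{no particle has jumped to }x^-\}}\prod_{y\in V_j}\varphi(y)^{h(y)}\prod_{z\in\partial_j}\varphi(z)^{k'_z}\,\varphi(z^-)^{-F_z(k'_z)} .
\]
A jump from $y$ to $y'$ multiplies it by $\varphi(y')/\varphi(y)$. It is therefore a non-negative martingale. Its initial value is
\[
\prod_{y\in V_j}\varphi(y)^{\eta(y)}\leq\exp\Big(-b^{-j}\sum_{y\in V_j}\eta(y)\Big).
\]
At the end, $h\leq1$, so the first product is at least $\exp(-2\sum_{V_j}\psi)\geq e^{-j}$. For $z\in\partial_j$, we also have
\[
-\log\varphi(z^-)\geq b^{-j}\qquad\hbox{and}\qquad-\log\varphi(z)\leq b^{-j-1}+b^{-2j-2}.
\]
On $\{N=0\}$, the ratio of the final value to the initial value is thus at least $\exp(-j+X_j-b^{-j-2}\bar k)$. The first claim follows from (\ref{mass}) and Fatou's lemma.

Using the second inequality in (\ref{mass}), we deduce that
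\[
q\leq e^j\,\E\big[e^{-N/(4b^j)}\big]^{b^j}\leq\exp\Big(j-\frac n4+\frac{\E[N^2]}{32\,b^j}\Big).
\]
It remains to choose the smallest $j\geq1$ such that $b^j\geq\nb^2$.
\end{proof}

Since vacant sites are rare, the domination (\ref{dom}) should be close to an equality. The next lemma gives the form of this fact that we need.

\begin{lem}\label{linear}
Fix $\delta\in(0,1/4)$ and let
\[
W_x=\min\Big(n,\ \min_{0\leq k\leq K}\big(F_x(k)-k/b+\delta k\big)\Big).
\]
If $\varepsilon$ is small enough, then $\E[W_x]\geq(1-3\delta)n$ for all large $n$.
\end{lem}

\begin{proof}
Let $k\leq K$. In this proof only, we apply Lemma \ref{sumrule} in $V=\T^x$, to the configuration $\eta+k\delta_x$ and to the edge $(x,x^-)$. Set $e=\psi-w$ on $\T^x$ and $e=0$ elsewhere. By Lemmas \ref{ghost} and \ref{sumrule},
\[
0\leq e\leq\psi\qquad\hbox{and}\qquad e(y)=a(y)+\frac1D\sum_{y'\sim y}e(y')\quad\hbox{for }y\in\T^x .
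\]
Iterate this identity along a random walk killed on leaving $\T^x$. Since $e$ vanishes at infinity, we get $e(x)\leq G\sum_{j\geq0}a_j$, where $a_j$ is the value of $a$ at distance $j$ from $x$.

If a site is vacant, then $N_z=0$ for its first child $z$. The bound $w\leq\psi$ and the Cauchy--Schwarz inequality therefore give
\[
a_j\leq C\min\big(b^{-j},Kq^{1/2}\big)\leq Cb^{-j/2}Kq^{1/4}.
\]
Now $e(x)=1/b-\E[F(k+1)-F(k)]$. Summing over $k$ and using Lemma \ref{mart}, we find
\[
n+k/b-\E[F(k)]\leq CK^2e^{-n/20}\qquad\hbox{for }k\leq K .
\]
Both sides of (\ref{dom}) are integers. Hence, for each $k\leq K$, they can be coupled so as to be equal outside an event of probability at most $CK^2e^{-n/20}$.

Let $B_1$ be the event that $F(k)\geq k/b-\delta k/2-\delta n$ for all $k\leq K$. By the coupling and Hoeffding's inequality,
\[
\P\{B_1^c\}\leq(K+1)\big(CK^2e^{-n/20}+e^{-4\delta^2n}\big),
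\]
which is $o(1/K)$ if $\varepsilon$ is small. Let $B_2$ be the event that $F(k)\geq k/b+(1-\delta)n$ for all the multiples $k$ of $\lceil\delta n\rceil$ in $[0,4n/\delta]$. The number of these multiples is bounded, so the coupling and Lemma \ref{moments}(b) give $\P\{B_2\}\to1$.

We always have $W_x\geq-K$, and $W_x\geq-\delta n$ on $B_1$. On $B_1\cap B_2$, we have $W_x\geq(1-2\delta)n$ for large $n$: use $B_1$ when $k\geq4n/\delta$, and use $B_2$ together with the monotonicity of $F$ otherwise. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{vacancy}}

\noindent\textbf{Upper bound on $q$.} Fix $\delta$ and $\varepsilon$ as in Lemma \ref{linear}, and take $j=\ell$. Since $k_z\leq u(z^-)$, the probability that $k_z>K$ for some $z\in\partial_\ell$ is negligible. The variables $(W_z)_{z\in\partial_\ell}$ are i.i.d., they lie in $[-K,K]$ for large $n$, and there are at least $K^3$ of them. By Hoeffding's inequality, the probability that their average is less than $\E[W_x]-1$ is at most $e^{-K/2}$, which is negligible as well. Outside these two events, (\ref{mass}) gives
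\[
X_\ell\geq\E[W_x]-1-\delta\bar k\geq(1-3\delta)n-1-2\delta X_\ell .
\]
Lemma \ref{mart} now shows that, up to a negligible term,
\[
q\leq\exp\Big(\ell-(1-b^{-\ell})\,\frac{(1-3\delta)n-1}{1+2\delta}\Big).
\]
We have $\ell\sim3\varepsilon n/\log b$. Letting $\varepsilon$ and then $\delta$ tend to $0$, we obtain $\limsup n^{-1}\log q\leq-1$.

\medskip
\noindent\textbf{Lower bound on $q$.} Fix $j\geq1$ and $\delta>0$, and let $k=\lceil(1+\delta)n\rceil$. For each $z\in\partial_j$, run $k$ walks from $z^-$ by reading the instructions as in Lemma \ref{ghost}. Let $t$ count the jumps which are read. With probability $(1-b^{-j})^{kb^j}$, none of these walks leaves $\T^x$.

Next, stabilize $\eta$ in each $\T^z$, $z\in\partial_j$, with the remaining instructions. Let $u'$ be the sum of these odometers. Independently of the walks, with probability at least $\alpha^{|V_j|}(\delta/(1+\delta))^{b^j}$, the configuration $\eta$ vanishes on $V_j$ and each $\T^z$ sends at most $k$ particles to $z^-$.

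When all this happens, $t+u'$ stabilizes $\eta$ in $\T^x$. Indeed, $t$ removes $k$ particles from $z^-$ for each $z$, and $u'$ brings back at most $k$. So $N=0$, and
\[
\liminf n^{-1}\log q\geq(1+\delta)\,b^j\log(1-b^{-j}).
\]
The right-hand side tends to $-1$ as $j\to\infty$ and $\delta\to0$. In view of (\ref{Uq}), we have proved that $\log U\sim-Dn$.

\medskip
\noindent\textbf{The odometer at the root.} Let $k=\lceil(1+\delta)GDn\rceil$. As in the proof of Lemma \ref{moments},
\[
\P\{u(o)>k\}\leq\P\Big\{\eta(o)+\sum_{|z|=1}N_z+\Bin(k,1/b)>k\Big\}.
\]
This tends to $0$ by Lemma \ref{moments}(b), because $k(1-1/b)\geq(1+\delta)Dn$. As $\delta$ is arbitrary and $\|u(o)\|_2\leq C\nb$, we get
\begin{equation}\label{upperu}
\E\big[(u(o)-GDn)_+\big]=o(n).
\end{equation}
On the other hand, if $u(o)\leq K$, then condition (\ref{stab}) at the root yields
\[
\Big(\frac1G+\delta\Big)u(o)\geq\sum_{|z|=1}W_z-1 .
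\]
For large $n$, this also holds when $u(o)>K$, since $W_z\leq n$. Taking expectations and using Lemma \ref{linear}, we find $\liminf m/n\geq GD$. Together with (\ref{upperu}), this proves that $m\sim GDn$ and that $u(o)/m\to1$ in $L^1$.\qed

\section{Proof of Theorem \ref{main}}\label{sec6}

We keep the setting of Section \ref{sec5} and the scales (\ref{scales}), with $\varepsilon<1/4$. The notation $\Delta_x$, $w$, $a$ refers again to $f=u(o)$. Our aim is to prove that $\chi$ and $1/U$ agree up to a fixed power of $K$. We first check that vacancy can be decided inside a subtree.

\begin{lem}\label{local}
Let $y\neq o$ and let $x$ be a descendant of $y$ at distance $\ell$. Let $U'$ (resp.\ $U''$) be the probability that $x$ is vacant in $\T^y$ for the configuration $\eta$ (resp.\ $\eta+K\delta_y$). For large $n$,
\[
U/2\leq U''\leq U'\leq3U .
\]
\end{lem}

\begin{proof}
By monotonicity, $U\leq U'$ and $U''\leq U'$. The probability that one of $K$ walks started from $y$ hits $x$ is at most $Kb^{-\ell}\leq1/2$. So Lemma \ref{ghost} gives $U''\geq U'/2$. Finally, Lemma \ref{lap}(b) gives $U''\leq U+\P\{u(y^-)>K\}$. The last term is negligible, hence $o(U)$ by Proposition \ref{vacancy}.
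\end{proof}

\subsection{Lower bound on the susceptibility}

\begin{prop}\label{lower}
For large $n$, we have $\chi\geq c/(K^4U)$.
\end{prop}

\begin{proof}
Let $|x|>\ell$ and let $y$ be the ancestor of $x$ at distance $\ell$. If $u_{\eta+\delta_x}(y)\leq K$, then $\Delta_x\leq\Phi_y(K)-\Phi_y(0)$. If $x$ is vacant, then it is vacant in $\T^y$, and the latter event is independent of $\Phi_y$. By (\ref{Lam}), Proposition \ref{cut}(b) and Lemma \ref{local},
\[
a(x)\leq Cb^{-|y|}\big(KU'+\nb(\nb/K)^r\big)\leq Cb^{-|y|}KU,
\]
provided $r$ is chosen large enough in terms of $\varepsilon$. Thus each level above $\ell$ contributes at most $\theta:=CK^4U$ to $\sum_xa(x)$.

For the first levels, the Cauchy--Schwarz inequality and Lemma \ref{envelope} give
\[
\sum_{|x|\leq\ell}a(x)\leq Cb^\ell\,\nb\,U^{1/2}.
\]
This tends to $0$ since $3\varepsilon<D/2$. By (\ref{flux}), $J_j\geq3/4-j\theta$ for all $j$. We conclude by taking $j=\lfloor1/(4\theta)\rfloor$ in (\ref{fluxcons}).
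\end{proof}

\subsection{Upper bound on the susceptibility}

Lemma \ref{surgery} creates a vacant site at a cost $e^{-C\nb}$, with no control on $C$. To get the right constant, we place the vacant site in a subtree which has no influence on $\Delta_x$.

\begin{prop}\label{upper}
There is a constant $C_3$, depending only on $b$ and $\lambda$, such that $\chi\leq K^{C_3}/U$ for large $n$.
\end{prop}

\begin{proof}
Fix $x\neq o$. For each of the $b^\ell$ descendants $z$ of $x$ at distance $\ell$, choose a descendant $y=y(z)$ of $z$ at distance $\ell$, and a descendant $x'=x'(z)$ of $y$ at distance $\ell$.

Consider the odometer of $\eta+k\delta_z+i\delta_{y^-}$ in $\T^z\setminus\T^y$. Let $O(k,i)$ be its flow from $z$ to $z^-$, and let $I(k,i)$ be its flow from $y^-$ to $y$. We say that $z$ is \emph{screening} if
\[
I(K,K)\leq K\qquad\hbox{and}\qquad O(k,K)=O(k,0)\ \hbox{ for all }k\leq K .
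\]
By Lemma \ref{ghost}, monotonicity and homogeneity,
\[
\E[O(k,K)-O(k,0)]\leq Kb^{-\ell}\qquad\hbox{and}\qquad\E[I(K,K)]\leq n+K/b+Kb^{-\ell}.
\]
So $z$ is screening with probability at least $1/3$ for large $n$. Let $B$ be the event that no $z$ is screening and satisfies $F_{y(z)}(K)\leq K$. The subtrees $\T^z$ are independent, so $\P\{B\}\leq(3/4)^{b^\ell}$, which is negligible.

Fix $z$. Let $\tilde u$ and $\tilde u^+$ be the odometers of $\eta$ and $\eta+\delta_x$ in $\T\setminus\T^y$. Define
\[
A_z=\{z\hbox{ is screening},\ \tilde u^+(z^-)\leq K\},\qquad\Theta_z=\big(\tilde u^+(o)-\tilde u(o)\big)\un_{A_z}.
\]
The variable $\Theta_z$ is independent of the particles and instructions in $\T^y$. We claim that, on $A_z\cap\{F_y(K)\leq K\}$,
\begin{equation}\label{screen}
\Delta_x=\Theta_z\qquad\hbox{and the flow of $u_\eta$ from $y^-$ to $y$ is at most }K .
\end{equation}
Indeed, let $k\leq K$ be the flow of $\tilde u$ from $z^-$ to $z$. Consider the function equal to $\tilde u$ outside $\T^z$, to the odometer of $\eta+k\delta_z+K\delta_{y^-}$ in $\T^z\setminus\T^y$, and to the odometer of $\eta+K\delta_y$ in $\T^y$. It sends at most $K$ particles in each direction across the edge $\{y^-,y\}$. It sends $O(k,K)=O(k,0)$ particles from $z$ to $z^-$, as $\tilde u$ does. It therefore stabilizes $\eta$. Since $u_\eta\geq\tilde u$, we get $u_\eta=\tilde u$ outside $\T^z$, together with the bound on the flow. The same argument applies to $\eta+\delta_x$, and (\ref{screen}) follows.

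We use (\ref{screen}) in both directions. First, since $\tilde u^+\leq u_{\eta+\delta_x}$,
\[
\Delta_x\leq\sum_z\Theta_z+\Delta_x\un_B+\sum_z\Delta_x\un_{\{u_{\eta+\delta_x}(z^-)>K\}} .
\]
Proposition \ref{cut}, applied to the subtree $\T^x$, then shows that
\begin{equation}\label{wTheta}
w(x)\leq\sum_z\E[\Theta_z]+\gamma\,\Lambda(x),
\end{equation}
where $\gamma$ is negligible and does not depend on $x$.

Second, consider the event that $F_y(K)\leq K$ and that $x'$ is vacant in $\T^y$ for $\eta+K\delta_y$. It is independent of $\Theta_z$, and it has probability at least $U/4$ by Lemma \ref{local}. On its intersection with $A_z$, (\ref{screen}) shows that $x'$ is vacant in $\T$ and that $\Delta_x=\Theta_z$. Using Lemma \ref{transport}, we obtain
\begin{equation}\label{aTheta}
a(x')\geq\lambda c_0^{3\ell}\,\E[\Delta_x;\ x'\hbox{ is vacant}]\geq\frac\lambda4\,c_0^{3\ell}\,U\,\E[\Theta_z].
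\end{equation}

The site $x'$ determines its ancestors $x$ and $z$. So we can sum (\ref{wTheta}) and (\ref{aTheta}) and use $\sum_{x'}a(x')\leq1$. With Corollary \ref{rough}, this gives
\[
\chi\leq w(o)+\frac{4}{\lambda c_0^{3\ell}U}+\gamma\,e^{C\nb}.
\]
The first term is at most $G$ and the last one tends to $0$. Since $b^\ell<bK^3$, the proposition follows.
\end{proof}

\subsection{Conclusion}

As $\varepsilon$ is arbitrary, Propositions \ref{vacancy}, \ref{lower} and \ref{upper} show that, uniformly over homogeneous configurations,
\begin{equation}\label{rates}
\log\chi\;\sim\;\log\frac1U\;\sim\;\frac mG\qquad\hbox{as }m\to\infty .
\end{equation}
Here we used (\ref{mn}) to replace $n\to\infty$ by $m\to\infty$.

Let $\eta$ have law $\nu_\mu$, with $\mu_c/2\leq\mu<\mu_c$. For $0\leq s<s_c:=\mu_c-\mu$, add a Poisson number of particles with mean $s$ at each site. All these configurations are homogeneous with $\alpha=1-\mu_c$ and with a common sequence $(A_r)$. By (\ref{known}) and (\ref{mn}), $m(s)$ is finite on $[0,s_c)$. Proposition \ref{deriv} shows that $m(\cdot)$ is locally absolutely continuous on this interval, with derivative $\chi(\cdot)$.

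The same proposition shows that the odometer remains finite at density $\mu+s+e^{-C(1+m(s))}$. By (\ref{known}), this forces
\[
e^{-C(1+m(s))}\leq s_c-s .
\]
Hence $m(s)\to\infty$ as $s$ increases to $s_c$, and $m=m(0)\to\infty$ as $\mu$ increases to $\mu_c$.

Fix $\delta\in(0,1)$. For $\mu$ close enough to $\mu_c$, (\ref{rates}) gives
\[
e^{(1-\delta)m(s)/G}\leq m'(s)\leq e^{(1+\delta)m(s)/G}\qquad\hbox{for almost every }s\in[0,s_c).
\]
Integrating these inequalities over $[0,s_c)$, we find
\[
\frac{G}{1+\delta}\,e^{-(1+\delta)m/G}\leq\mu_c-\mu\leq\frac{G}{1-\delta}\,e^{-(1-\delta)m/G}.
\]
Therefore $m\sim G\log\frac1{\mu_c-\mu}$. The convergence in $L^1$ is part of Proposition \ref{vacancy}, and assertions (b) and (c) follow from (\ref{rates}).\qed

\section{Other graphs}

The results of Section \ref{sec2} hold on any transient regular graph. The heuristic given in the introduction also makes sense in this generality, with $G$ the expected number of visits of a simple random walk to its starting point. It is thus natural to ask whether Theorem \ref{main} holds, with this value of $G$, on non-amenable Cayley graphs and on $\Z^d$ in high dimension.

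Our proof does not cover these graphs. Both the moment estimates of Section \ref{sec3} and Proposition \ref{cut} rely on the fact that a single edge splits the tree into two independent parts.

\end{document}
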